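\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\loc}{{\operatorname{loc}}}
\newcommand{\boi}[2]{{]#1,#2[}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\title{The uniqueness threshold for conservation laws\\ with continuous flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study scalar conservation laws in $d\geq2$ dimensions whose flux is merely continuous. We find the necessary and sufficient condition on the moduli of continuity of the flux components under which bounded entropy solutions are always unique. For a common modulus $\omega$ it is the divergence of $\int_0\omega^{-d/(d-1)}$. The same condition characterizes conservation of mass. When it fails, uniqueness fails even for smooth data that vanish at infinity and lie in every $L^p$ with $p>1$. This settles the uniqueness question for data vanishing at infinity left open by Andreianov, B\'enilan and Kruzhkov.
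\end{abstract}

\section{Introduction}

Our subject is the Cauchy problem
\begin{equation}\label{eq:claw}
u_t+\nabla\cdot f(u)=0,\qquad u(0,\cdot)=u_0\in L^\infty(\R^d),\qquad d\geq2.
\end{equation}
For Lipschitz $f$ the entropy solution is unique \cite{kruzhkov}. If $f$ is only continuous, then wave speeds are unbounded, and a disturbance may arrive from infinity in finite time. The natural way to measure the flux is
\begin{equation}\label{eq:mod}
|f_j(a)-f_j(b)|\leq\omega_j(|a-b|)\qquad(j=1,\dots,d),
\end{equation}
where each $\omega_j$ is a \emph{modulus}, that is, a concave increasing homeomorphism of $[0,\infty[$. On a bounded range every continuous flux has such moduli.

The question of which moduli guarantee uniqueness goes back to B\'enilan \cite{benilan} and Kruzhkov--Hildebrand \cite{kh}. The best sufficient condition we know of is
\begin{equation}\label{eq:bk}
\liminf_{r\downarrow0}\ r^{1-d}\,\omega_1(r)\cdots\omega_d(r)<\infty,
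\end{equation}
due to Kruzhkov--Panov \cite{kp1,kp2} and B\'enilan--Kruzhkov \cite{bk}. Some condition is needed: \cite{kp1} contains an example of non-uniqueness for $d=2$, with H\"older exponents whose sum is less than $1$. To our knowledge no condition has been shown to be both necessary and sufficient for general moduli.

The data in that example do not decay. For data vanishing at infinity, Andreianov, B\'enilan and Kruzhkov \cite{abk} constructed a largest and a smallest entropy solution (see \cite{panov} for general data). They proved uniqueness for integrable data when $d-1$ components of $f$ are monotone. Whether decay at infinity restores uniqueness for every continuous flux was left open. (The recent examples in \cite{gsv} concern a different mechanism, where solutions become unbounded.)

We answer both questions. Call a sequence $L^0,L^1,\ldots\in\R^d$ a \emph{chain} if $L^0=(1,\dots,1)$ and each $L^n$ arises from $L^{n-1}$ by doubling a single component, whose index we call $i(n)$. We think of $L^n$ as the side lengths of a box of volume $2^n$. The \emph{cost} of the chain is
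\begin{equation}\label{eq:cost}
\sum_{n\geq1}2^n\,\omega_{i(n)}^{-1}\big(2^{-n}L^n_{i(n)}\big).
\end{equation}
The $n$th term is the mass needed to fill the $n$th box with a density that can carry unit flux through the face just moved.

\begin{theorem}\label{th:main}
For any moduli $\omega_1,\dots,\omega_d$ the following are equivalent.
\begin{itemize}
\item[(a)] Every chain has infinite cost.
\item[(b)] For every $f$ satisfying \eqref{eq:mod} and every $u_0\in L^\infty$, there is at most one entropy solution.
\item[(c)] The same holds for those $u_0\geq0$ that are $C^\infty$, tend to $0$ at infinity and lie in $L^p$ for all $p>1$.
\item[(d)] For every $f$ satisfying \eqref{eq:mod}, entropy solutions with $u_0\in L^1\cap L^\infty$ satisfy $\int u(t)\,dx=\int u_0\,dx$ for a.e.\ $t$.
\end{itemize}
If all $\omega_j$ equal $\omega$, then (a) is equivalent to
\begin{equation}\label{eq:osgood}
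\int_0^1\omega(r)^{-d/(d-1)}\,dr=\infty.
\end{equation}
\end{theorem}

For example, if $\omega(r)=r^{1-1/d}|\log r|^\beta$ near $0$, then uniqueness is guaranteed exactly for $\beta\leq1-1/d$, while \eqref{eq:bk} requires $\beta\leq0$. For $d=2$ we reduce (a) to a single series in Section \ref{sec:special}. It turns out that the product $\omega_1\omega_2$ does not determine the answer.

No integrability condition weaker than $L^1$ is enough for uniqueness:

\begin{theorem}\label{th:orlicz}
Let $\Phi:[0,\infty[\,\to[0,\infty[$ be nondecreasing, with $\Phi(s)=o(s)$ as $s\downarrow0$. There are a continuous $f$ and a $C^\infty$ function $u_0\geq0$, tending to $0$ at infinity and with $\int\Phi(u_0)\,dx<\infty$, for which \eqref{eq:claw} has two different entropy solutions.
\end{theorem}

We do not decide whether data in $L^1\cap L^\infty$ can have two solutions when (a) fails.

The examples have a parallel in the work of Elling and Roberts \cite{er} on steady and self-similar flow. They exploit the fact that reflection through the origin preserves the Rankine--Hugoniot condition but reverses the entropy inequality. As a result a forward sector holds at most one wave, whereas a backward sector may hold infinitely many and need not be determined by its end states. We build a pattern of infinitely many steady and self-similar contact discontinuities in an orthant. In the forward orientation it is admissible and carries all its mass to infinity in finite time. In the backward orientation it brings mass in from infinity, and violates the entropy inequality only on the walls of the orthant. We remove that violation by placing larger, but decaying, values behind the walls. Mass also enters along a shock in the example of \cite{kp1}, and the use of a polygonal flux goes back to Dafermos \cite{dafermos}.

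The uniqueness proof starts, as in \cite{kp2,bk}, from Kruzhkov's inequality for the difference of two solutions. Instead of fixing a test function in advance, we let a box grow in whichever directions carry the flux.

\section{Entropy solutions}

Write $a\vee b=\max(a,b)$. We call $u\in L^\infty(\boi0T\times\R^d)$ a \emph{subsolution} with data $u_0$ if
\[
\iint(u\vee c)\,\phi_t+f(u\vee c)\cdot\nabla\phi\ dx\,dt+\int(u_0\vee c)\,\phi(0,x)\,dx\geq0
\]
for all $c\in\R$ and all smooth $\phi\geq0$ with compact support in $[0,T[\,\times\R^d$. An \emph{entropy solution} is a subsolution that is also a weak solution of \eqref{eq:claw}. This is equivalent to Kruzhkov's definition. Both notions are preserved under bounded a.e.\ convergence of $u$ and $u_0$ together with locally uniform convergence of $f$.

We use three standard facts \cite{kruzhkov,kp2,bk}.
\begin{itemize}
\item[(K1)] If $f$ is continuous and $u,v$ are entropy solutions with the same data, then for $\phi$ as above
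\[
\iint|u-v|\phi_t+\sgn(u-v)\big(f(u)-f(v)\big)\cdot\nabla\phi\ dx\,dt\geq0.
\]
\item[(K2)] If $f$ is Lipschitz, there is a unique global entropy solution $u$. It obeys the maximum principle and has finite speed of propagation. Any subsolution $z$ with data $z_0$ satisfies $\int(z-u)_+(t)\,dx\leq\int(z_0-u_0)_+\,dx$ for a.e.\ $t$.
\item[(K3)] If Lipschitz fluxes converge locally uniformly to $f$, and $u_0\in L^1\cap L^\infty$, then a subsequence of their solutions converges in $C([0,\infty[\,;L^1_\loc)$ to an entropy solution for $f$ with $\|u(t)\|_1\leq\|u_0\|_1$.
\end{itemize}
(K3) holds because (K2) controls translations in $x$ independently of the flux, while the equation bounds $u_t$ in $W^{-1,\infty}$.

We call a function \emph{polyhedral} if it is constant on each piece of a finite partition of $\boi0T\times\R^d$ into polyhedra, with no jump across a plane $t=\text{const}$. Consider a jump with higher value $a$ and lower value $b$. Let the spatial unit normal $\nu$ point to the side of $b$, and let $s$ be the speed in direction $\nu$.

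\begin{lemma}\label{lem:jump}
A polyhedral function is a subsolution, with its trace at $t=0$ as data, if each of its jumps satisfies
\begin{equation}\label{eq:jump}
\nu\cdot\big(f(a)-f(c)\big)\geq s(a-c)\qquad\text{for all }c\in[b,a].
\end{equation}
\end{lemma}
\begin{proof}
The distribution $(u\vee c)_t+\nabla\cdot f(u\vee c)$ is a measure on the jumps. Its density is $0$ if $c\geq a$. If $c<a$, it is a positive multiple of $s(a-c')-\nu\cdot(f(a)-f(c'))$, where $c'=b\vee c$.
\end{proof}

\section{Uniqueness}\label{sec:uniq}

Since $\omega_j^{-1}$ is convex and vanishes at $0$,
\begin{equation}\label{eq:mono}
V\omega_j^{-1}(y/V)\quad\text{is nonincreasing in $V$ and increasing in $y$.}
\end{equation}

Let $w\geq0$ be smooth and bounded on $\R^d$. For $\ell\in\boi0\infty^d$ consider the box $\prod_j[-\ell_j/2,\ell_j/2]$. Let $V$ be its volume, $M$ the integral of $w$ over it, and $w_j$ the mean of $w$ over the two faces normal to $e_j$. Then
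\begin{equation}\label{eq:dM}
\ell_j\,\frac{\partial M}{\partial\ell_j}=Vw_j.
\end{equation}

\begin{lemma}\label{lem:grow}
Assume that $w\not\equiv0$ and that for some constant $K$
\begin{equation}\label{eq:box}
M\leq K\sum_{j=1}^d\frac V{\ell_j}\,\omega_j(w_j)
\end{equation}
whenever all $\ell_j$ are sufficiently large. Then some chain has finite cost.
\end{lemma}
\begin{proof}
1. Choose $R$ so that \eqref{eq:box} and $M>0$ hold on $\boi R\infty^d$. Put $\kappa=1/(2dK)$, and call $j$ \emph{active} at $\ell$ if
\begin{equation}\label{eq:active}
\frac V{\ell_j}\,\omega_j(w_j)>\kappa M.
\end{equation}
These $d$ open conditions cover $\boi R\infty^d$. Let $\beta_1,\dots,\beta_d$ be a subordinate smooth partition of unity. Starting from any point of $\boi R\infty^d$, solve
\[
\frac{d}{ds}\log\ell_j=\beta_j(\ell)\qquad(s\geq0).
\]
The solution is global, with $V(s)=V(0)e^s$. By \eqref{eq:dM}, $dM/ds=V\sum_j\beta_jw_j$.

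2. Rescale by
\[
\lambda=(\kappa M/4)^{1/(d-1)},\qquad\tilde\ell=\ell/\lambda,\qquad\tilde V=V/\lambda^d.
\]
Then \eqref{eq:active} becomes
\begin{equation}\label{eq:active2}
w_j>\omega_j^{-1}(4\tilde\ell_j/\tilde V).
\end{equation}
Since $\lambda$ is nondecreasing,
\begin{equation}\label{eq:rate}
\frac d{ds}\log\tilde\ell_j\leq\beta_j.
\end{equation}
Since $d/(d-1)>1$,
\begin{equation}\label{eq:finite}
\sum_j\int_0^\infty\beta_j\,\tilde V\omega_j^{-1}(4\tilde\ell_j/\tilde V)\,ds
\leq\int_0^\infty\lambda^{-d}\,\frac{dM}{ds}\,ds<\infty.
\end{equation}

3. We claim that some $\tilde\ell_j$ is unbounded. Otherwise all $\tilde V/\tilde\ell_j$ are bounded, so by \eqref{eq:active2} there is a $\delta>0$ with $w_j\geq\delta$ whenever $j$ is active. Then $dM/ds\geq\delta V$, which gives $M\geq\delta V/2$ for $s\geq1$. By \eqref{eq:active} an active $j$ then has
\[
\ell_j\leq2\omega_j(\|w\|_\infty)/(\kappa\delta).
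\]
Only active sides grow, so $\ell$ stays bounded. This contradicts $V\to\infty$.

4. Consider the pairs $(j,m)$, $m\geq1$, for which $\tilde\ell_j\geq2^{m-1}$ at some time, and let $s(j,m)$ be the first such time. There are infinitely many pairs, but only finitely many in any bounded time interval. List them in order of $s(j,m)$, with smaller $m$ first in case of a tie. Let the pair $(j,m)$ double side $j$ from $2^{m-1}$ to $2^m$. This defines a chain $(L^n)$.

Let $(j,m)$ be the $n$th pair. Discarding finitely many, we may assume that $m\geq2$ and $\tilde\ell_j(0)<2^{m-2}$. Up to time $s(j,m)$ we have $\tilde\ell_l\leq L^n_l$ for every $l$, and so $\tilde V\leq2^n$. The interval $[s(j,m-1),s(j,m)]$ has a subinterval on which $\tilde\ell_j$ goes from $2^{m-2}$ to $2^{m-1}$ and satisfies $4\tilde\ell_j\geq2^m=L_j^n$. By \eqref{eq:rate} the integral of $\beta_j$ over it is at least $\log2$. By \eqref{eq:mono} it contributes at least
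\[
(\log2)\,2^n\omega_j^{-1}(2^{-n}L^n_j)
\]
to the $j$th integral in \eqref{eq:finite}. For fixed $j$ these intervals do not overlap. Hence the cost \eqref{eq:cost} is finite.
\end{proof}

\begin{theorem}\label{th:uniq}
In Theorem \ref{th:main}, (a) implies (b) and (d).
\end{theorem}
\begin{proof}
Let $u,v$ be entropy solutions with the same data, and fix $T'<T$. Set
\[
w=\frac1{T'}\int_0^{T'}|u-v|\,dt,\qquad
F=\frac1{T'}\int_0^{T'}(T'-t)\sgn(u-v)\big(f(u)-f(v)\big)\,dt.
\]
Test functions $(T'-t)_+\psi(x)$ in (K1) give $w+\nabla\cdot F\leq0$, and Jensen's inequality gives $|F_j|\leq T'\omega_j(w)$. Both inequalities survive mollification of $w$ and $F$, the second by Jensen again. Integrate the mollified inequality over a box and apply Jensen on each pair of faces. We obtain \eqref{eq:box} with $K=2T'$. By (a) and Lemma \ref{lem:grow}, $w\equiv0$. This proves (b).

Now let $u_0\in L^1\cap L^\infty$. By (b), $u$ is the solution given by (K3). Suppose that $|\int u(T')-\int u_0|=2J>0$. Let $w$ and $F$ be mollifications of
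\[
\frac1{T'}\int_0^{T'}|u|\,dt\qquad\text{and}\qquad\int_0^{T'}\big(f(u)-f(0)\big)\,dt.
\]
Again $|F_j|\leq T'\omega_j(w)$, and $\nabla\cdot F$ is the mollification of $u_0-u(T')$. So every sufficiently large box has
\[
J\leq2T'\sum_j\frac V{\ell_j}\,\omega_j(w_j).
\]
In particular $w\not\equiv0$. Since $M\leq\|u_0\|_1$, we have \eqref{eq:box} with $K=2T'\|u_0\|_1/J$. This contradicts (a), by Lemma \ref{lem:grow}.
\end{proof}

\section{Steady and self-similar contacts}\label{sec:pattern}

Let $\Or=\boi0\infty^d$. Its $j$th \emph{wall} is $\Pi_j=\{x_j=0,\ x_l>0\text{ for }l\neq j\}$.

\subsection{Parameters}

The construction depends on the following parameters, which we choose in Section \ref{sec:choice}.
\begin{itemize}
\item[(P1)] Indices $i(n)\in\{1,\dots,d\}$ for $n\geq1$, with $i(n+1)\neq i(n)$. Each of $1,\dots,d$ occurs among $i(2),i(3),\dots$.
\item[(P2)] Vectors $L^n\in\Or$ for $n\geq0$, with $L^0=L^1$. For $n\geq1$, $L^{n+1}$ arises from $L^n$ by multiplying component $i(n+1)$ by a factor $\geq2$. With $V_n=\prod_jL^n_j$ we require $h_n:=L^n_{i(n)}/V_n\to0$.
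\item[(P3)] Numbers $\epsilon_n>0$ for $n\geq0$, with finite sum.
\end{itemize}
By (P2), for all $n\geq0$ and all $j$,
\begin{equation}\label{eq:h}
h_{n+1}=L^n_{i(n+1)}/V_n,\qquad L_j^{n+1}/V_{n+1}\leq L^n_j/V_n.
\end{equation}

Put $t_n=\sum_{m\geq n}\epsilon_m$. Let $c^n_j=t_m$, where $m\geq n$ is minimal with $i(m+1)=j$, and let $c_j^n=0$ if there is no such $m$. Thus
\begin{equation}\label{eq:c}
c^n_{i(n+1)}=t_n>c^{n+1}_{i(n+1)},\qquad c^n_j=c^{n+1}_j\leq t_{n+1}\quad\text{for }j\neq i(n+1).
\end{equation}
Define
\[
\tau_0=t_0,\qquad\tau_n=t_n-c^n_{i(n)}\quad(n\geq1).
\]
Then $\tau_n\geq\epsilon_n$. If $n'>n\geq1$ is the next index with $i(n')=i(n)$, then $\tau_n=t_n-t_{n'-1}\leq t_n-t_{n'}$. If there is no such index, then $\tau_n=t_n$. Summing separately for each value of $i(n)$, we find
\[
\sum_{n\geq0}\tau_n\leq S:=(d+1)t_0.
\]

\subsection{Flux}

Define levels $k_0>k_1>\dots\to0$ by
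\begin{equation}\label{eq:k}
\Delta_n=\tau_n/V_n,\qquad k_n=\sum_{m\geq n}\Delta_m\leq S/V_n.
\end{equation}
Let $f$ vanish outside $\boi0{k_0}$, take the values
\[
f(k_n)=-h_ne_{i(n)}\qquad(n\geq1),
\]
and be affine on each $[k_{n+1},k_n]$. It is continuous on $\R$ and Lipschitz on each $[k_n,\infty[$. By \eqref{eq:h} its derivative on $\boi{k_{n+1}}{k_n}$ is
\begin{equation}\label{eq:a}
a_n=\frac1{\tau_n}\Big(L^n_{i(n+1)}e_{i(n+1)}-L^n_{i(n)}e_{i(n)}\Big),
\end{equation}
where the second term is omitted for $n=0$.

\begin{lemma}\label{lem:flux}
For $0\leq c\leq k_n$ and each $j$,
\[
-L^n_j/V_n\leq f_j(c)\leq0,\qquad|f_j(k_n)-f_j(c)|\leq\frac{L^n_j}{\tau_n}\,(k_n-c).
\]
\end{lemma}
\begin{proof}
By \eqref{eq:h} the first bound holds at every $k_m$ with $m\geq n$, and hence in between. It implies the second for $c\leq k_{n+1}$, where $k_n-c\geq\tau_n/V_n$. The remaining case follows because $f$ is affine on $[k_{n+1},k_n]$.
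\end{proof}

\subsection{The pattern}

Define the linear functions
\[
\theta_n(x)=\sum_jc^n_j\,\frac{x_j}{L^n_j},\qquad\sigma_n(x)=\sum_j\frac{x_j}{L^n_j}.
\]
Let $T=\min_jc_j^1$, which is positive by (P1), and set
\[
G_n=\{(t,x)\in\boi0T\times\Or:\ \theta_n(x)<t,\ \sigma_n(x)<1\},\qquad W=\sum_{n\geq0}\Delta_n1_{G_n}.
\]
The faces $\theta_n=t$ are self-similar and the faces $\sigma_n=1$ are steady.

By (P2) and \eqref{eq:c}, the difference $\theta_n-\theta_{n+1}$ is a positive multiple of $x_{i(n+1)}$. For $n\geq1$ the same is true of $\sigma_n-\sigma_{n+1}$. Moreover $\sigma_0=\sigma_1\leq\theta_1/T$ on $\Or$, so $G_0$ and $G_1$ have no steady face. It follows that the closure of $G_n$ in $\boi0T\times\Or$ lies in $G_{n+1}$. Hence $W=k_0$ on $G_0$, $W=k_n$ on $G_n\setminus G_{n-1}$, and $W=0$ elsewhere. Each truncation $W\vee k_N$ is polyhedral.

\begin{lemma}\label{lem:W}
\begin{itemize}
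\item[(i)] Each jump of $W\vee k_N$ inside $\boi0T\times\Or$ satisfies \eqref{eq:jump} with equality.
\item[(ii)] If the trace of $W$ on $\Pi_j$ equals $k_n$ on a set of positive measure, then $f_j(k_n)=0$.
\item[(iii)] $W$ is a weak solution with data $0$.
\item[(iv)] The mass $\int W(t)\,dx$ is positive, nondecreasing and at most $S$. It tends to $0$ as $t\downarrow0$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The jump is a face of some $G_n$ and separates $k_n$ from $k_{n+1}$. By \eqref{eq:a} and the definition of $\tau_n$,
\[
a_n\cdot\nabla\theta_n=1\quad(n\geq0),\qquad a_n\cdot\nabla\sigma_n=0\quad(n\geq1).
\]
So $(1,a_n)$ is tangent to the face, which means $s=\nu\cdot a_n$. On $[k_{n+1},k_n]$ we have $f(k_n)-f(c)=(k_n-c)a_n$, and the claim follows.

(ii) If $f_j(k_n)\neq0$, then $n\geq1$ and $j=i(n)$. On $\Pi_{i(n)}$ we have $\theta_{n-1}=\theta_n$ and $\sigma_{n-1}=\sigma_n$. So $G_{n-1}$ and $G_n$ have the same trace there, and the value $k_n$ does not occur.

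(iii) By (i), $W\vee k_N$ satisfies the Rankine--Hugoniot condition away from the walls. By (ii), its normal flux jumps by at most $h_N$ across a wall. Its trace at $t=0$ is $k_N$. Now let $N\to\infty$.

(iv) The section of $G_n$ at time $t$ increases with $t$. Its volume is positive, is at most $V_n$, and tends to $0$ as $t\downarrow0$. Since $\sum\Delta_nV_n\leq S$, dominated convergence applies.
\end{proof}

\section{The forward sector}

$W$ is not admissible, because on each wall the higher value lies on the side $x_j>0$. Reflection puts it on the other side.

\begin{theorem}\label{th:forward}
$U(t,x)=W(T-t,-x)$ is an entropy solution whose data are nonnegative, nonzero and in $L^1\cap L^\infty$, and $\|U(t)\|_1\to0$ as $t\uparrow T$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:W}(iii) and (iv) it remains only to show that $U$ is a subsolution. Consider the jumps of $U\vee k_N$. Those inside $-\Or$ still satisfy \eqref{eq:jump} with equality. On the wall $-\Pi_j$ we have $\nu=e_j$ and $s=0$, and the higher value $a$ has $f_j(a)=0$ by Lemma \ref{lem:W}(ii). So \eqref{eq:jump} reads $f_j(c)\leq0$, which is true. Apply Lemma \ref{lem:jump} and let $N\to\infty$.
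\end{proof}

\section{The backward sector}

The other way to make the walls admissible is to raise the values outside $\Or$. The simplest choice is the constant $k_0$. Since $f(k_0)=f(0)=0$, the preceding argument shows that
\[
k_01_{\R^d\setminus\Or}\qquad\text{and}\qquad k_01_{\R^d\setminus\Or}+W
\]
are two entropy solutions of the same Riemann problem. We now replace $k_0$ by values that decay.

\subsection{A decaying subsolution}

For $0\leq t<T$ define
\begin{align*}
B_n(t)&=\Big\{x:\ |x_j|<L^n_j\Big(1+\frac{T-t}{\tau_n}\Big)\text{ for all }j\Big\},\\
H_n(t)&=\{x\in B_n(t):\ x_j<0\text{ for some $j$ with }f_j(k_n)=0\}.
\end{align*}
The sets $H_n(t)$ do not meet $\Or$. Put
\[
Z=W+\sup_nk_n1_{H_n(t)},\qquad z_0=\sup_nk_n1_{H_n(0)}.
\]
Then $z_0$ vanishes on $\Or$. It tends to $0$ at infinity, because each $B_n(0)$ is bounded. By \eqref{eq:k}, $T\leq t_0$ and $\tau_n\geq\epsilon_n$, every nondecreasing $\Phi$ with $\Phi(0)=0$ satisfies
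\begin{equation}\label{eq:decay}
\int\Phi(z_0)\,dx\leq\sum_{n\geq0}\Phi(S/V_n)\,V_n\,(2+2t_0/\epsilon_n)^d.
\end{equation}

\begin{lemma}\label{lem:Z}
For each $N$, $Z\vee k_N$ is a subsolution with data $z_0\vee k_N$.
\end{lemma}
\begin{proof}
The function is polyhedral, so we check \eqref{eq:jump}. Inside $\Or$ it holds by Lemma \ref{lem:W}(i).

Suppose that the inner trace at a point of $\Pi_j$ is $k_n$, with $n<N$. Then $f_j(k_n)=0$ by Lemma \ref{lem:W}(ii). The point has $\sigma_n\leq1$, so it lies in $B_n(t)$. Hence the outer trace is at least $k_n$.

It follows that at every remaining jump the higher value is some $k_n$ taken on $H_n(t)$, and the jump lies on the boundary of $H_n(t)$. There are two cases.

1. It lies on a face of $B_n(t)$. Then $\nu=\pm e_j$ and $s=-L_j^n/\tau_n$, so \eqref{eq:jump} follows from Lemma \ref{lem:flux}.

2. It lies on a plane $x_j=0$ with $f_j(k_n)=0$. Then $\nu=e_j$ and $s=0$, so \eqref{eq:jump} reads $f_j(c)\leq0$.
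\end{proof}

\subsection{Two solutions}

Let $\mu=\int W(T/2)\,dx>0$.

\begin{theorem}\label{th:backward}
If $u_0\geq0$ is bounded and $\|u_0-z_0\|_1<\mu/2$, then \eqref{eq:claw} has global entropy solutions $\overline u$ and $\underline u$ with
\[
\int_\Or\underline u(t)\,dx<\frac\mu2<\int_\Or\overline u(t)\,dx\qquad\text{for a.e.\ }t\in\boi{T/2}T.
\]
\end{theorem}
\begin{proof}
1. We approximate from above, as in \cite{abk}. Let $u^N$ be the entropy solution for the Lipschitz flux $f(\cdot\vee k_N)$ and data $u_0\vee k_N$. Since $u^N\geq k_N$, it is also an entropy solution for $f$ and for $f(\cdot\vee k_{N+1})$. By (K2), $u^N$ decreases in $N$. Its limit $\overline u$ is an entropy solution with data $u_0$. By Lemma \ref{lem:Z} and (K2),
\[
\int(Z\vee k_N-u^N)_+(t)\,dx\leq\|z_0-u_0\|_1
\]
for a.e.\ $t<T$. Fatou's lemma gives $\int(Z-\overline u)_+(t)\,dx<\mu/2$. For $t>T/2$ we have $\int_\Or Z(t)\,dx\geq\mu$, and the bound for $\overline u$ follows.

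2. Let $f^N$ be affine on $[0,k_N]$ and equal to $f$ elsewhere. It is Lipschitz, its components are nonpositive, and $f^N\to f$ uniformly. Let $u^{N,R}\geq0$ be its entropy solution with data $u_01_{\{|x|<R\}}$, for $R=1,2,\dots$. This solution has compact support in $x$.

Take a smooth nondecreasing $\vartheta$ that equals $0$ on $]-\infty,0]$ and $1$ on $[1,\infty[$, and let $\psi(x)=\prod_j\vartheta(x_j/\delta)$. Then
\[
\frac d{dt}\int u^{N,R}\psi\,dx=\int f^N(u^{N,R})\cdot\nabla\psi\,dx\leq0.
\]
Letting $\delta\downarrow0$, we obtain
\[
\int_\Or u^{N,R}(t)\,dx\leq\int_\Or u_0\,dx\leq\|u_0-z_0\|_1.
\]
By (K3) there is one subsequence of $N$ along which $u^{N,R}$ converges for every $R$. By (K2) the limits increase with $R$. They converge to an entropy solution $\underline u$ with data $u_0$ that satisfies the same bound.
\end{proof}

\begin{remark}\label{rem:smooth}
We may take $u_0\in C^\infty$ with $0\leq u_0\leq z_0$. Indeed $z_0$ is locally constant at almost every point where it is positive. So in each open cube of the unit lattice we can approximate it from below, as closely as we like in $L^1$, by a smooth function with compact support in that cube.
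\end{remark}

\section{Choice of parameters}\label{sec:choice}

\begin{theorem}\label{th:nec}
If some chain has finite cost, then (c) and (d) of Theorem \ref{th:main} fail.
\end{theorem}
\begin{proof}
1. Insert two rounds of the doublings $1,\dots,d$ at the start of the chain. This multiplies each later term of \eqref{eq:cost} by at most $4^d$, so the cost stays finite. The index $i(n)$ changes infinitely often, since otherwise $2^{-n}L^n_{i(n)}$ would eventually be constant and the cost infinite.

Keep only the last box of each run of equal indices. Number these boxes $L^1,L^2,\dots$, with indices $i(1),i(2),\dots$, and put $L^0=L^1$. With
\[
r_n=\omega_{i(n)}^{-1}(h_n)\quad(n\geq1),\qquad r_0=0,
\]
the sum $\sum V_nr_n$ is a subseries of the cost, hence finite. In particular $h_n\to0$, so (P1) and (P2) hold. For (P3) take
\[
\epsilon_n=V_n(r_n+r_{n+1})+(n+1)^{-2}.
\]

2. We check \eqref{eq:mod}. For each $n$ with $i(n)=j$, the function $-f_j$ is a tent of height $h_n=\omega_j(r_n)$ on $[k_{n+1},k_{n-1}]$. These intervals do not overlap, and $f_j$ vanishes outside them. By the choice of $\epsilon_n$, both $\Delta_{n-1}$ and $\Delta_n$ are at least $r_n$. So over a distance $\delta$ the tent, extended by zero, varies by at most
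\[
\omega_j(r_n)\min(1,\delta/r_n)\leq\omega_j(\delta),
\]
by concavity. The supremum $-f_j$ of the tents obeys the same bound.

3. Theorem \ref{th:forward} now contradicts (d). Since $V_n\geq2^{n-1}V_1$, \eqref{eq:decay} gives
\[
\int z_0^p\,dx\leq C_p\sum_nV_n^{1-p}(n+1)^{2d}<\infty\qquad\text{for all }p>1.
\]
So Theorem \ref{th:backward} and Remark \ref{rem:smooth} contradict (c).
\end{proof}

Clearly (b) implies (c). Theorems \ref{th:uniq} and \ref{th:nec} therefore prove the equivalence of (a)--(d).

\begin{proof}[Proof of Theorem \ref{th:orlicz}]
Let $i(n)$ run cyclically through $1,\dots,d$, and take $\epsilon_n=2^{-n}$. Then $h_n\to0$ for any choice of the factors in (P2), and $t_0$ and $S$ do not depend on that choice. Since $V\Phi(S/V)\to0$ as $V\to\infty$, we can choose the factors successively so that the $n$th term of \eqref{eq:decay} is at most $2^{-n}$ for $n\geq2$. Apply Theorem \ref{th:backward} and Remark \ref{rem:smooth}.
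\end{proof}

\section{Special cases}\label{sec:special}

\subsection{A common modulus}

We prove the last statement of Theorem \ref{th:main}. Let all $\omega_j$ equal $\omega$, and put
\[
b_m=2^{dm}\,\omega^{-1}\big(2^{-(d-1)m}\big).
\]
In any chain, for each $m\geq1$ there is a step at which the longest side first becomes $2^m$. The volume is then at most $2^{dm}$, so by \eqref{eq:mono} this step costs at least $b_m$. Conversely, in the chain that doubles the sides cyclically, each step of the $m$th round costs at most $2^db_{m-1}$. Hence (a) is equivalent to $\sum b_m=\infty$. We have
\[
\int_0^1\omega(r)^{-d/(d-1)}\,dr=\int_0^\infty\min\big\{1,\omega^{-1}(V^{-(d-1)/d})\big\}\,dV,
\]
and the integrand on the right is monotone. Splitting the integral at the points $V=2^{dm}$ shows that $\sum b_m=\infty$ is equivalent to \eqref{eq:osgood}.

\subsection{Two dimensions}

Let $d=2$, with arbitrary moduli. Put $\rho_0=1$, and let $\rho_{m+1}$ be the largest $r$ for which $\omega_j(r)\leq\omega_j(\rho_m)/2$ holds for both $j=1$ and $j=2$.

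\begin{theorem}\label{th:plane}
Condition (a) is equivalent to
\[
\sum_m\frac{\rho_m}{\omega_1(\rho_m)\,\omega_2(\rho_m)}=\infty.
\]
\end{theorem}
\begin{proof}
Put $X_m=1/\omega_2(\rho_m)$ and $Y_m=1/\omega_1(\rho_m)$, so that the $m$th term is $g_m=X_mY_m\rho_m$. From $m$ to $m+1$ both numbers at least double, and one of them exactly doubles.

Take any chain and a large $m$, and consider the first box $(X,Y)$ with $X>X_m$ or $Y>Y_m$. By symmetry assume $X/2\leq X_m<X$ and $Y\leq Y_m$. By \eqref{eq:mono} this step costs
\[
XY\omega_1^{-1}(1/Y)\geq X_mY_m\,\omega_1^{-1}(1/Y_m)=g_m.
\]
No step is counted for two values of $m$. So $\sum g_m=\infty$ implies (a).

Conversely, round $X_m,Y_m$ up to powers of two $X_m',Y_m'$. We join these boxes, for large $m$, into a chain. By symmetry assume $X_{m+1}=2X_m$. Double the first side once, at cost
\[
X'_{m+1}Y'_m\,\omega_1^{-1}(1/Y'_m)\leq8g_m.
\]
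Then double the second side until it is $Y'_{m+1}$, at total cost at most
\[
2X'_{m+1}Y'_{m+1}\,\omega_2^{-1}(1/X'_{m+1})\leq8g_{m+1}.
\]
So $\sum g_m<\infty$ yields a chain of finite cost.
\end{proof}

\begin{remark}
Consider moduli that are given near $0$ by
\[
\omega_1=\omega_2=(r|\log r|)^{1/2}\qquad\text{or by}\qquad\omega_1=r|\log r|^2,\quad\omega_2=|\log r|^{-1}.
\]
Both pairs have the product $r|\log r|$. The first satisfies \eqref{eq:osgood}, so it guarantees uniqueness. For the second, $|\log\rho_m|$ eventually doubles at each step, so the series converges and uniqueness can fail. Hence no condition on the product alone, such as \eqref{eq:bk}, can be both necessary and sufficient.
\end{remark}

\end{document}
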